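\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\F}{\mathbf F}
\newcommand{\C}{\mathbf C}\newcommand{\PP}{\mathbf P}\newcommand{\e}{\mathbf e}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nn}{N_{\mathrm{ns}}}\newcommand{\Ns}{N_{\mathrm{s}}}
\newcommand{\g}{\mathfrak g}\newcommand{\sll}{\mathfrak{sl}_2}\newcommand{\bG}{\overline G}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{The Classification of Rational Isolated $j$-invariants}
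\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the non-CM rational numbers lying below an isolated point on some modular curve $X_1(N)$ are $-140625/8$, $-9317$, $351/4$ and $-162677523113838677$. This was conjectured by Bourdon, Hashimoto, Keller, Klagsbrun, Lowry-Duda, Morrison, Najman and Shukla, who verified it for elliptic curves of small conductor. The proof is unconditional. In particular, it does not assume Serre's uniformity conjecture.
\end{abstract}
\maketitle

\section{Introduction}

Away from the cusps, a point of the modular curve $X_1(N)$ is an elliptic curve together with a point of order $N$. Following \cite{BELOV}, a closed point of degree $d$ is \textbf{isolated} if it moves neither in a pencil of degree $d$ nor in a family of effective divisors parametrized by a positive rank abelian subvariety of the Jacobian. It is \textbf{sporadic} if the curve has only finitely many points of degree at most $d$. Sporadic points are isolated. The image on the $j$-line of such a point, for any $N$, is called an \textbf{isolated} or \textbf{sporadic $j$-invariant}.

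Every CM $j$-invariant is sporadic \cite[Theorem 7.1]{BELOV}. Four non-CM isolated $j$-invariants in $\Q$ are known:
\begin{itemize}
\item $-140625/8$, from sporadic cubic points on $X_1(21)$ \cite{Najman};
\item $-9317$, from sporadic points of degree 6 on $X_1(37)$ \cite{vH};
\item $351/4$, from points of degree 9 on $X_1(28)$ \cite{BGRW};
\item $-162677523113838677$, from a point of degree 18 on $X_1(37)$; see \cite{BHK} and its appendix by Derickx and van Hoeij.
\end{itemize}
Let $\mathcal J$ be the set of these four numbers. The main theorem of \cite{BHK} is the following.

\begin{theorem}[{\cite[Theorem 2]{BHK}}]\label{old}
Let $E/\Q$ be a non-CM elliptic curve whose conductor is at most $500000$, or has no prime factor above $7$, or is a prime at most $3\cdot10^8$. If $j(E)$ is isolated, then $j(E)\in\mathcal J$.
\end{theorem}

Its authors conjecture that the restriction on the conductor can be dropped \cite[Conjecture 4]{BHK}. This is known for points of odd degree \cite{BGRW} and for prime power level \cite{BE}. Terao \cite{Terao} deduced the conjecture from a conjecture of Zywina which contains Serre's uniformity conjecture. Bourdon \cite{Bourdon} proved unconditionally that levels with two prime factors contribute finitely many rational isolated $j$-invariants. We prove the whole conjecture.

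\begin{theorem}\label{main}
Let $N$ be any positive integer, and let $x\in X_1(N)$ be a non-cuspidal, non-CM isolated point with $j(x)\in\Q$. Then $j(x)\in\mathcal J$.
\end{theorem}

\begin{corollary}\label{cor}
There are exactly $17$ isolated $j$-invariants in $\Q$: the $13$ CM values and the elements of $\mathcal J$. Exactly $15$ are sporadic: the CM values, $-140625/8$ and $-9317$. Every point as in Theorem \ref{main} lies above one of eight closed points, two on $X_1(21)$, two on $X_1(28)$ and four on $X_1(37)$.
\end{corollary}

\begin{remark}
The proof needs no new machine computation. It does use results of others that were obtained by computer, some of them in recent preprints, most notably a theorem of Mayle and Rouse \cite{MR}. They are stated in Section \ref{s:back}. Ranks and newform data are those of \cite{LMFDB}.
\end{remark}

\subsection{Key Components of the Proof}
A closed point which makes up at least $1/12$ of its fiber over the $j$-line has degree larger than the genus, so it is not isolated. We therefore do not need the adelic image of $E$. It is enough to show that each Galois orbit of torsion points either has density at least $1/12$ or is determined at a small level.

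Ramification and group theory reduce the action at each prime to an action on a very small set. At a non-split Cartan prime $p\ge11$ this set has at most three elements, so entanglement between such primes is a linear relation among quadratic or cubic classes. The central result, Theorem \ref{rel}, says that there is no cubic relation and at most one quadratic relation.

\subsection{Connection to Serre's Uniformity Problem}
Mazur's method fails for $X_{\mathrm{ns}}^+(p)$ for lack of a rank zero quotient. Bourdon \cite{Bourdon} observed that entanglement curves often do have one, and suggested a formal immersion argument. We produce the required quotients in all the levels that occur, by reducing a modular symbol modulo a prime of the level, and deduce that a relation forces $j\in\Z$. We then apply Runge's method. This two-step strategy is that of Bilu and Parent \cite{BP}. It was used at a single non-split Cartan prime by Le Fourn and Lemos \cite{LL} and by Furio and Lombardo \cite{FL}. Here a positivity argument makes the upper bound for $|j|$ smaller than a lower bound coming from divisibility, so no isogeny estimate is needed.

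\subsection{Outline}
Section \ref{s:back} contains background, and Section \ref{s:over} sets up the argument. Section \ref{s:local} treats one prime at a time, and Section \ref{s:rel} treats relations among non-split Cartan primes. Sections \ref{s:none}--\ref{s:two} divide the proof according to the primes $p$ for which Galois is intransitive on the lines of $E[p]$. Section \ref{s:end} concludes.

\section{Background}\label{s:back}

Throughout, $E/\Q$ is a non-CM elliptic curve with invariant $j$ and discriminant $\Delta$. Isogenies are defined over $\Q$. We write $a\sim b$ if $a/b$ is a rational square, so that $\Delta\sim j-1728$. We write $\kappa_a$ for the character of $\Q(\sqrt a)$.

\subsection{Isolated Points and Orbits}
Let $T_p$ be the Tate module and $V_p=T_p\setminus pT_p$. Give $V=\prod_pV_p$ its invariant probability measure. Let $G\le\GL_2(\widehat\Z)$ be generated by the Galois image and $-1$. Its images in $\GL_2(\Z_p)$ and $\GL_2(\Z/n\Z)$ are $G_p$ and $G(n)$.

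The closed points of $X_1(N)$ above $j$ are the $G$-orbits on $V$ modulo $N$. For $v\in V$, let $x_N(v)$ be the corresponding point and $\delta(v)$ the measure of $Gv$. We say that $v$ \textbf{descends to level} $M$ if $Gv$ is the preimage of its reduction modulo $M$. We call $v$ \textbf{harmless} if no $x_N(v)$ is isolated. The following criteria are standard.

\begin{lemma}\label{crit}
Suppose $x=x_N(v)$ is isolated.
\begin{enumerate}
\item We have $\delta(v)<1/12$.
\item If $v$ descends to level $M$, then $x_{\gcd(M,N)}(v)$ is isolated.
\item If $J_1(N)(\Q)$ is finite, then $j\in\Z[1/2N]$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Riemann--Roch, $\deg x$ is at most the genus. In particular $N\ge5$, so the genus is less than $\mu/12$, where $\mu$ is the degree of the $j$-map. Since $\deg x\ge\delta(v)\mu$, we get (i). In (ii), $x$ is the whole fiber above its image, and \cite[Theorem 4.3]{BELOV} applies.

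For (iii), suppose $\ord_q j<0$ for a prime $q\nmid2N$. Then $x$ has the same reduction as an effective cuspidal divisor $D$ over $\Q_q^{\mathrm{nr}}$. The class of $x-D$ is torsion by Manin--Drinfeld and reduces to zero, so it is zero. Thus $x$ moves in a pencil.
\end{proof}

\subsection{Galois Representations}
We write $\Ns(n)$ and $\Nn(n)$ for the normalizers of split and non-split Cartan subgroups, and $S_4(p)$ for the exceptional group with projective image $S_4$. Thus $\Nn(p)=C_p\rtimes\langle\sigma_p\rangle$, where $C_p=\F_{p^2}^\times$ and $\sigma_p$ is conjugation.

\begin{theorem}\label{images}\leavevmode
\begin{enumerate}
\item \textup{\cite{Mazur,BPR,Zywina,BDMTV,FL}} The group $G(3)$ is reducible, full, $\Ns(3)$ or $\Nn(3)$. If $p\ge5$ and $G(p)$ is not full, then it is one of the following:
\begin{itemize}
\item reducible, with $p\in\{5,7,11,13,17,37\}$;
\item $\Nn(p)$, with $p\ne13,17$;
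\item $\Ns(5)$, $\Ns(7)$ or $S_4(5)$;
\item the index $3$ subgroup of $\Nn(5)$, which also lies in $\Ns(5)$;
\item a subgroup of $\Ns(7)$, with $j=2^{-7}\cdot3^3\cdot5\cdot7^5$;
\item $S_4(13)$. This occurs for three values of $j$. Two have denominator $3^{13}$ and belong to curves of conductors $50700$ and $61347$. The third, $j_4$, has denominator $5^{13}61^{13}$.
\end{itemize}
\item \textup{\cite{RSZB,SZ,BBHJM}} If $G(3)$ is irreducible, then $G_3$ has level dividing $9$ and index at most $27$. If $G(3)$ is full, then $G_3$ is full or is Elkies' group of index $27$. If $G(3)$ is reducible, then the level of $G_3$ divides $27$, and it divides $9$ unless $E$ has a cyclic $9$-isogeny.
\item \textup{\cite{RSZB,Greenberg}} If $G(5)$ is $S_4(5)$ or $\Ns(5)$, then $G_5$ has level $5$, except for one $j$, which belongs to a curve of conductor $21175$. If $p\in\{5,7\}$, $E$ has a $p$-isogeny, and its isogeny class has no cyclic $p^2$-isogeny, then $G_p$ has level $p$.
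\end{enumerate}
\end{theorem}

We use the following $j$-maps \cite{SZ,Zywina,Elkies}. For $\Nn(3)$ we have $j=t^3$. For $\Nn(4)$ we have $j=4t^3(8-t)$, so $\Delta<0$. For $\Nn(8)$ we have in addition $8-t=64(s+1)/(s^2-2)^2$, so $\ord_2j\ge15$. For $\Nn(5)$ and for Elkies' group, respectively,
\begin{gather}
j=\frac{5^3(t+1)(2t+1)^3(2t^2-3t+3)^3}{(t^2+t-1)^5},\label{j5}\\
j=\frac{3^7(t^2-1)^3(t^6+3t^5+6t^4+t^3-3t^2+12t+16)^3(2t^3+3t^2-3t-5)}{(t^3-3t-1)^9}.\label{j9}
\end{gather}
In \eqref{j9} we always have $\ord_3j\ge5$, so $\ord_3\Delta$ is odd. The integral values of \eqref{j9} come from the Thue equations $m^3-3mn^2-n^3=1$ and $3$, whose solutions give $t\in\{\infty,0,\pm1,\pm2,-\frac12,-\frac13,-\frac32\}$ \cite{Elkies,Tz}.

For a closed subgroup $H\le\GL_2(\Z_p)$ and $n\ge1$, put $\g_n(H)=\{X\bmod p:1+p^nX\in H\}$. Then $\g_n(H)\subseteq\g_{n+1}(H)$ unless $p^n=2$, in which case squaring sends $X$ to $X+X^2$. If $v\in V_p$ and $\g_n(H)v=E[p]$ for all $n\ge m$, then $Hv\supseteq v+p^mT_p$. The condition holds when these $\g_n(H)$ contain $\sll$, $\F_{p^2}$ or $\F_{p^2}\sigma_p$.

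\subsection{Points on Modular Curves}
We use the Mazur--Kenku list of degrees of cyclic isogenies without comment. We also need the following.

\begin{theorem}\label{known}\leavevmode
\begin{enumerate}
\item \textup{\cite[Theorem 8.1]{DM}} If $E$ has a $3$-isogeny and $G(p)=\Nn(p)$ with $p\ge5$, then $j\in\Z[1/p]$.
\item \textup{\cite[Theorem 6.2]{DR}, after \cite{Lemos}} If $G(r)\le\Ns(r)$ for a prime $r$, then $G(p)\not\le\Nn(p)$ for all other primes $p\ge5$. For $r=2$ the hypothesis means that $E$ has a $2$-isogeny.
\item \textup{\cite{DGJ,Chiloyan}} If $E$ has a $7$- or $13$-isogeny, then $G(3)\not\le\Nn(3)$. If $E$ has a $13$-isogeny, then $G(4)\not\le\Nn(4)$.
\item \textup{(Schoof--Tzanakis, Kenku, Baran; see \cite[\S2]{Furio})} Let $j\in\Z$. Then $G(11)\not\le\Nn(11)$. If $G(7)\le\Nn(7)$ or $G(9)\le\Nn(9)$, then $G$ has index at most $504$.
\item \textup{\cite{BE}} If $j$ lies below an isolated point on some $X_1(p^n)$, then $j\in\mathcal J$.
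\item \textup{\cite{KM}, \cite[Theorem 3.1]{DEHMZ}} The curve $X_1(20)$ has no non-cuspidal quadratic point. The groups $J_1(72)(\Q)$ and $J_1(108)(\Q)$ are finite.
\end{enumerate}
\end{theorem}

\begin{theorem}[{Mayle, Rouse \cite[Theorem 1]{MR}}]\label{MR}
Let $n\le70$, with $n\notin\{46,55,57,58,62,69\}$. If the modular curve $X_{G(n)}$ has a non-constant map to an elliptic curve over $\Q$ of rank $0$, then $j$ appears in \textup{\cite[Table 1]{MR}}.
\end{theorem}

That table gives a model and the adelic index for each entry. It contains the values with an $11$-, $17$- or $37$-isogeny, and $2^{-7}\cdot3^3\cdot5\cdot7^5$. The discriminants of the models show that every entry is covered by Theorem \ref{old}, apart from
\[
j_1=2^{15}7^5,\qquad j_2=-2^{-10}3^35^411^317^3,\qquad j_3=-2^23^75^3439^3.
\]
These have adelic indices $84$, $240$ and $216$.

\section{Overview of the Argument}\label{s:over}

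\subsection{Reduction to Finite Sets}
Let $A_p$ be the set of $g\in G_p$ which, acting on the factor $V_p$ alone, preserve every $G$-orbit in $V$. This is an open normal subgroup of $G_p$; the idea is close to Terao's closures \cite{Terao}. Put
\[
W_p=A_p\backslash V_p,\qquad \bG_p=G_p/A_p.
\]
The group $\bG_p$ acts faithfully on $W_p$, and each $G$-orbit in $V$ is the preimage of an orbit in $\prod W_p$. We call $p$ \textbf{negligible} if $W_p$ is a point. If each $W_p$ is a quotient of $V_p$ modulo $p^{n_p}$, then every $v$ descends to level $\prod p^{n_p}$.

\begin{lemma}\label{star}
The map $G\to\bG_p$ factors through the image of $G$ in $\prod_{p'\ne p}\bG_{p'}$. Hence every chief factor of $\bG_p$, with its $G$-action, occurs in some other $\bG_{p'}$. If $p\ge5$ and $G(p)$ is full, then $p$ is negligible.
\end{lemma}
\begin{proof}
If $g\in G$ has $g_{p'}\in A_{p'}$ for all $p'\ne p$, then $g_p$ preserves every orbit. This gives the first two claims. For the last, $\mathrm{PSL}_2(\F_p)$ is not a composition factor of any other $G_{p'}$, by Theorem \ref{images}. So $A_p$ contains $\SL_2(\F_p)$ modulo $p$, and hence contains $\SL_2(\Z_p)$.
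\end{proof}

A $G$-set with two elements is given by a character $\alpha$ of order at most 2. On a $G$-set with three elements, identified with $\F_3$, the action is $y\mapsto\epsilon(g)y+c(g)$. Let $G^0$ be the closed subgroup generated by squares. We call the homomorphism $c\colon G^0\to\F_3$ a \textbf{cubic class}, and $\epsilon$ its \textbf{sign}. Conjugation by $g$ multiplies $c$ by $\epsilon(g)$, so a linear relation among cubic classes splits into relations among classes of the same sign.

\begin{lemma}\label{count}
Suppose $\prod W_p$ is a quotient of a product of $G$-sets with two or three elements. Let $r_2$ and $r_3$ be the dimensions of the spaces of relations among their characters and among their cubic classes. Then $\delta(v)\ge2^{-r_2}3^{-r_3}$.
\end{lemma}
\begin{proof}
The orbits of $G$ on the product of the two-element sets have density $2^{-r_2}$. The group $G^0$ acts trivially there, and its orbits on the product of the other sets have density $3^{-r_3}$.
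\end{proof}

\subsection{Settled $j$-invariants}
We call $j$ \textbf{settled} if it belongs to a curve covered by Theorem \ref{old}, or is one of $j_1,\dots,j_4$.

\begin{lemma}\label{settled}
Theorem \ref{main} holds for settled $j$.
\end{lemma}
\begin{proof}
For $j_1$, the group $G$ has index dividing 4 in the preimage of $\Nn(7)$ \cite[\S2]{Furio}. For $j_3$, which is the value of \eqref{j9} at $-3/2$, it has index dividing 8 in the preimage of Elkies' group. Both groups are transitive on $V$; for the second, see the proof of Lemma \ref{small}. The value $j_2$ comes from both $X_{\mathrm{ns}}^+(4)$ and $X_{\mathrm s}^+(5)$, so $G$ has index dividing 4 in a group whose orbits have measure at least $1/3$. Thus $\delta(v)\ge1/12$ in all three cases.

Let $j=j_4$. An isogeny of prime degree would preserve the image $S_4(13)$ and multiply $\ord_{61}j$ by that prime or its inverse, so there is none. For $p\ne13$, inertia at 5 or 61 contains a transvection modulo $p$. Hence the primes $p\ge5$ other than 13 have full image and are negligible. For $p=2,3$, pro-$p$ inertia at 61 and Lemma \ref{star} put a conjugate of $\mat1101$ in $A_p$. Its $G_p$-conjugates generate $\SL_2(\Z_p)$. So every prime but 13 is negligible, and Theorem \ref{known}(v) applies.
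\end{proof}

\emph{From now on $j$ is not settled.} Then $v$ is harmless if it descends to a prime power level, by Theorem \ref{known}(v). It is also harmless if it descends to level 12, 14 or 15, since $X_1(12)$ has genus 0, while $X_1(14)$ and $X_1(15)$ have genus 1 and no non-cuspidal rational point.

No $j_i$ is a cube, and the proof above shows that none admits a 2-isogeny. So a curve isogenous to $E$ is again not settled if it has a 2-isogeny or its $j$-invariant is a cube.

\subsection{Orbits on Cyclic Subgroups}
The functions on $\PP^1(\Z/m\Z)$ decompose as $\bigoplus_{d\mid m}U_d$. Here $U_d$ is the irreducible representation of $\GL_2(\Z/d\Z)$ on the functions orthogonal to those of lower level. Let
\[
\Sigma=\{m:U_m^G\ne0\}.
\]
A prime $p$ lies in $\Sigma$ exactly when $G$ is intransitive on $\PP^1(\F_p)$. The product of two coprime elements of $\Sigma$ lies in $\Sigma$. If $m'\mid m$ and every divisor of $m$ in $\Sigma$ divides $m'$, then the orbits on $\PP^1(\Z/m\Z)$ are preimages of orbits on $\PP^1(\Z/m'\Z)$.

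\begin{lemma}\label{sigma}\leavevmode
\begin{enumerate}
\item None of $14,15,21,24,26,27,35,39,48,49,54,70$ lies in $\Sigma$.
\item If $3$, $5$ or $7$ lies in $\Sigma$, then $G(4)\not\le\Nn(4)$.
\item If $2$ or $3$ lies in $\Sigma$, then $G(5)\not\le S_4(5)$. In particular $G(5)\not\le\Ns(5)$.
\item If $G(3)\le\Nn(3)$, then $4,8,10,16\notin\Sigma$, and the isogeny class of $E$ has no cyclic $25$-isogeny.
\item $E$ gives no rational point on a genus one modular curve of level dividing $12$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H\ge G(n)$, and let $m\in\Sigma$ be prime to $n$. Suppose the elliptic curve $A$ is a factor of the Jacobian of $X_0(m)\times_{X(1)}X_H$. At the primes dividing $m$, the automorphic representation of $A$ has conductor dividing $m$, so it contains $U_m$ \cite{Casselman}. It therefore has a vector fixed by $G(m)\times H$, and $X_{G(mn)}$ maps onto $A$. If $A$ has rank 0, this contradicts Theorem \ref{MR} for all levels below.

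In (i) take $n=1$ and $A$ of conductor $m$. For the other statements we use these rank 0 factors.
\[
\begin{array}{c|ccc|cc|cc}
H&\multicolumn{3}{c|}{\Nn(4)}&\multicolumn{2}{c|}{S_4(5)}&\multicolumn{2}{c}{\Nn(3)}\\\hline
m&3&5&7&2&3&4&10\\
\text{genus}&1&1&2&1&1&1&2\\
\text{conductor of }A&48&80&112&50&75&36&90
\end{array}
\]
The factor for $m=4$ serves also for $m=8,16$. The middle curve of a cyclic 25-isogeny would give a point on $X_{\mathrm s}(5)\times_{X(1)}X_{\mathrm{ns}}^+(3)$. This curve has level 15 and maps onto $y^2+y=x^3+156$, which has conductor 225 and rank 0. Finally, a curve as in (v) has conductor dividing 144, hence rank 0.
\end{proof}

\section{Orbits at a Single Prime}\label{s:local}

\subsection{Non-split Cartan Primes}
The ramification arguments here go back to Serre \cite{Serre}; see also \cite{Furio,Bourdon}. The divisibility of $j$ in type (c) below is due to Furio and Lombardo \cite{FL}.

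\begin{lemma}\label{formal}
Suppose a quadratic twist of $E$ has good supersingular reduction over a tame extension $K$ of $\Q_p^{\mathrm{nr}}$. Let $\mu$ be the valuation of the coefficient of $X^p$ in $[p](X)$, with $\ord p=1$.

If $\mu\ge p/(p+1)$, then $W_p$ is a quotient of $V_p$ modulo $p$. Otherwise, if the numerator of $\mu$ is prime to $p$, then $p^{2n-1}$ divides $\#G(p^n)$ for all $n$.
\end{lemma}
\begin{proof}
The Galois image of the twist over $K$ lies in $G$ and is trivial away from $p$, so it lies in $A_p$. Now use Newton polygons. In the first case every point of order $p^n$ has valuation $1/(p^{2n}-p^{2n-2})$. So wild inertia fixes $E[p]$ and has orbits of size $p^{2n-2}$ on these points. In the second case some point of order $p^n$ has valuation $\mu/(p^{2n-1}(p-1))$.
\end{proof}

For $p\ge5$, put $d_p=3$ if $\ord_pj$ is positive and prime to 3, put $d_p=2$ if $\ord_p(j-1728)$ is positive and odd, and put $d_p=1$ otherwise. A quadratic twist of $E$ is semistable over the extension $K$ of $\Q_p^{\mathrm{nr}}$ of degree $d_p$.

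\begin{lemma}\label{ns}
Let $p\ge5$ and $G(p)\le\Nn(p)$. Then $\ord_pj\ge0$, every prime $q$ with $\ord_qj<0$ satisfies $q\equiv\pm1\pmod p$, and $W_p$ is a quotient of $C_p$. If $G(p)=\Nn(p)$, then $p$ has one of the following types.
\begin{itemize}
\item[(a)] $d_p=1$, and $p$ is negligible.
\item[(b)] $d_p=2$, $p\equiv3\pmod4$, $p^3\mid j-1728$, and $W_p$ is a quotient of $C_p/C_p^2$.
\item[(c)] $d_p=3$, $p\equiv2\pmod3$, $p^4\mid j$, and $W_p$ is a quotient of $C_p/C_p^3$.
\item[(d)] $p=7$, $d_7=3$, and $W_7$ is a quotient of $\F_7^\times$ via the norm.
\end{itemize}
\end{lemma}
\begin{proof}
An element of $\Nn(p)$ with eigenvalues in $\F_p$ has eigenvalue ratio $\pm1$. Applied to Frobenius on a Tate curve, this gives $q\equiv\pm1$ for $q\ne p$.

Suppose the reduction at $p$ is potentially ordinary or multiplicative. The eigenvalue ratio on inertia is the cyclotomic character times a character of order $d_p$. This forces $p=7$ and $d_7=3$. Inertia over $K$ lies in $A_7$. It contains a reflection, and an element $1+7X$ with $X$ of rank one modulo 7. As $A_7$ is normal, $\g_1(A_7)\supseteq\F_{49}\sigma_7$, and $A_7$ contains all elements of $C_7$ of norm one modulo 7. This is (d).

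Otherwise the reduction is supersingular, which gives the congruences on $p$. Since $p\nmid\#G(p)$ and $\mu\in\frac1{d_p}\Z$, Lemma \ref{formal} shows that $\mu\ge1$ and that $W_p$ is a quotient of $C_p$. The Hasse invariant has simple zeros. So $\mu\ge1$ means $\ord_p(j-1728)\ge2$ if $d_p=2$, and $\ord_pj\ge3$ if $d_p=3$. Equality is excluded by the definition of $d_p$.

Inertia over $K$ acts on $E[p]$ through the index $d_p$ subgroup of a non-split Cartan subgroup \cite{Serre}. Unless $(p,d_p)=(5,3)$, its projective order exceeds 2, so it equals $C_p^{d_p}$. In the remaining case it could instead be generated by an element of order 8 outside $C_5$. The normal closure of such an element is transitive, so then 5 is negligible.
\end{proof}

Let $\epsilon_p$ be the character of $\Nn(p)/C_p$. It is odd. For $p\equiv3\pmod4$, including $p=3$, the set $C_p/C_p^2$ has character $\alpha_p=\epsilon_p\kappa_{-p}$. In type (c), the set $C_p/C_p^3$ has a cubic class $c_p$ of sign $\epsilon_p$. In type (d), the set $\F_7^\times$ gives $\alpha_7$ and $z_7$. Here $z_7$ and $z_3$ denote the cubic cyclotomic characters of conductors 7 and 9.

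It follows that $\#\bG_p$ is divisible only by $2$, $3$ and $p$. By Lemma \ref{star}, \emph{for $p\ge5$ every normal pro-$p$ subgroup of $G_p$ lies in $A_p$.}

\subsection{The Primes 2, 3 and 5}

\begin{lemma}\label{four}
No $\bG_p$ has a chief factor of order $4$.
\end{lemma}
\begin{proof}
For odd $p$, such a factor can only be the Klein subgroup of the projective image $S_4$, where either $p=3$ with full image or $G(5)=S_4(5)$. These two factors are not isomorphic, since the sign characters are $\kappa_{-3}$ and $\kappa_5$. By Lemma \ref{star} it suffices to treat odd $p$. If the factor occurs in $\bG_p$, the same lemma shows that $\ker(G\to G_2)$ maps to a normal subgroup of $S_4$ not containing it. So $G\to S_4$ factors through $G_2$. Then its quotient $S_3$ is $G(2)$, and $\Delta\sim-3$ or $5$.

By \cite{DD}, either $G(4)\le\Nn(4)$, in which case $\Delta<0$ and $p=3$, or $G_2=\GL_2(\Z_2)$. The only quotient $S_4$ of the latter is its action on the cosets of $\Nn(4)$. If $p=3$, then in either case these conditions define a modular curve of level 12 and index 24. It has two cusps, no elliptic point of order 2 and three of order 3. Its genus is 1, contrary to Lemma \ref{sigma}(v).

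If $p=5$, then $U_4\otimes\kappa_{-1}$ factors through $S_4$, as the three-dimensional representation in which a 4-cycle has trace 1. This also occurs in $U_5$. So $G$ fixes a vector in $U_{20}\otimes\kappa_{-1}$, and $X_{G(20)}$ maps onto the twist of $X_0(20)$ by $-1$. That curve has rank 0, contrary to Theorem \ref{MR}.
\end{proof}

We say that 3 is \textbf{wild} if $G_3$ has index 27, the reduction at 3 is potentially good, and the image $\Phi$ of inertia at 3 on the prime-to-3 torsion has order divisible by 3.

\begin{lemma}\label{small}\leavevmode
\begin{enumerate}
\item If $2\notin\Sigma$, then $W_2$ is a quotient of $V_2$ modulo $4$. It is a quotient of $V_2$ modulo $2$ unless $G(4)\le\Nn(4)$.
\item If $G(5)=S_4(5)$, then $W_5$ is a quotient of a set of three pairs of lines, with a cubic class $c_5'\ne0$ of sign $\kappa_5$.
\item If $G(3)=\Ns(3)$, then $\g_1(G_3)v=E[3]$ for all $v\in V_3$.
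\item Let $G(3)$ be full. If $3$ is not wild, then it is negligible. If it is wild, then $\Phi$ is nonabelian of order $12$, and $W_3$ is a quotient of a product of two three-element sets. Their classes are $z_3$ and a class $c_3\ne0$ of odd sign.
\item Let $G(3)=\Nn(3)$. If $3$ is not wild, then $W_3$ is a quotient of $C_3$. If it is wild, then $G(9)=\Nn(9)$, and $W_3$ is a quotient of the product of $C_3$ and two three-element sets as in \textup{(iv)}.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take $\omega\in G_2$ of order 3, and $n\ge1$ maximal with $G(2^n)\le\Nn(2^n)$, the normalizer of $\langle\omega\rangle$. Under $\omega$ we have $M_2(\F_2)=\F_4\oplus\F_4\sigma_2$, with the first summand trivial and the second irreducible. Maximality and coprime action give $\g_n(G_2)\supseteq\F_4\sigma_2$, and squaring gives the same in all later layers. By Lemma \ref{four} this also holds for $A_2$. So $W_2$ is a quotient of $V_2$ modulo $2^n$.

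If $n\ge3$, then $\ord_2j\ge15$. We can then solve $j=b(b-24)^3/(b-27)$ with $b\in64\Z_2$. Lemma \ref{formal} applies to $y^2+b^{1/3}xy+y=x^3$, with $\mu\ge2$.

(ii) By Lemma \ref{four}, $A_5$ contains the quaternion group modulo 5. It contains $1+5M_2(\Z_5)$ by Theorem \ref{images}(iii).

(iii) The index bound gives $\dim\g_1(G_3)\ge3$. If the claim failed, $\g_1(G_3)$ would be the hyperplane of matrices sending $v$ into a given line. Its normalizer fixes the line of $v$, whereas $G(3)$ is irreducible.

(iv), (v) If $G(3)$ is full, then $A_3$ contains a quaternion group $Q$ by Lemma \ref{four}. Taking commutators with $Q$, we see that $\g_n(A_3)$ contains $\sll$ whenever $\g_n(G_3)$ does. If $G(3)=\Nn(3)$, the same holds for $\F_9\sigma_3$, since no other $\bG_p$ has a chief factor of order 9. This proves the claims unless $G_3$ has index 27, that is, unless $G(9)$ is Elkies' group or $\Nn(9)$. In those cases it shows that $W_3$ is a quotient of $V_3$ modulo 9.

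Elkies' group modulo 9 contains $\SL_2(\F_3)\times\langle4\rangle$, and its quotient by $Q$ is $S_3\times\Z/3\Z$. An element of order 3 which is nontrivial modulo 3 is not triangular in any basis, since its cube would have nonzero corner entry. So this subgroup of order 72 acts simply transitively on the points of order 9. This gives the description of $W_3$ in (iv), and the one in (v) is clear. In the wild case of (iv), $\#\Phi=12$ because $\ord_3\Delta$ is odd, and $\Phi$ is then nonabelian.

It remains to treat index 27 when 3 is not wild. A Sylow 3-subgroup of $G(9)$ has order 9, contains the scalar 4, and acts freely on the points of order 9. So $G(9)$ contains no element $\mat4*01$, and the reduction is potentially supersingular. It becomes good over an extension of degree dividing 4. As $27\nmid\#G(9)$, Lemma \ref{formal} shows that $W_3$ is a quotient of $V_3$ modulo 3.
\end{proof}

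\section{Relations Among Non-split Cartan Primes}\label{s:rel}

\begin{theorem}\label{rel}\leavevmode
\begin{enumerate}
\item The classes $c_p$, for $p$ of type \textup{(c)}, are linearly independent.
\item The characters $\alpha_p$, for $p\ge11$ of type \textup{(b)}, satisfy at most one nontrivial relation. If they satisfy one, then $j\in\Z$.
\end{enumerate}
\end{theorem}

Each $c_p$ and $\alpha_p$ is nontrivial, so a relation involves $k\ge2$ primes. Let $N$ be their product, and identify the points of order $N$ with $C=\prod_{p\mid N}C_p$. The relation gives a character $\chi=\prod\chi_p$ of $C$, trivial on scalars, with all $\chi_p$ cubic or all quadratic, such that
\begin{equation}\label{inv}
\chi+\bar\chi\ \text{ is a $G$-invariant function on the points of order $N$.}
\end{equation}
Indeed, in the cubic case we may assume that the signs agree. The relation then says that an affine action of $G$ on $\F_3$ factors through a 2-group, so it has a fixed point, and we choose the identification accordingly. It follows that $G(N)\le H$, where $H$ is generated by $\ker\chi$ and $\prod\sigma_p$ in the cubic case, and by $\ker\chi$ and all the $\sigma_p$ in the quadratic case.

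\subsection{A Non-vanishing Result}
Put $\Gamma=\mathrm{PGL}_2(\Z/N\Z)$. Let $D$ and $B$ be its diagonal and upper triangular subgroups, and put $u=\mat1101$ and $w=\mat0{-1}10$. We use the same letters in each factor $\Gamma_p$. We write $\e$, with a subscript, for the idempotent attached to a subgroup, a character or an irreducible representation. Let $X$ be the quotient by scalars of the full level $N$ modular curve over $\Q$. It is geometrically disconnected, $\Gamma$ acts on it over $\Q$, and its quotient by $D$ is $X_0(N^2)$.

Let $\ell\ge11$ be the largest prime dividing $N$. Put $s_\ell=-1$, and $s_p=1$ for $p\ne\ell$. If an irreducible representation $\pi_p$ of $\Gamma_p$ has dimension above 1, then each nontrivial character of $\langle u\rangle$ occurs in it once. So $\dim\pi_p^D=1+\dim\pi_p^B$. We call $\pi=\bigotimes\pi_p$ \textbf{admissible} if, for each $p$, we have $\dim\pi_p>1$ and $\pi_p^B=0$, and $w$ acts on the line $\pi_p^D$ by $s_p$.

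\begin{lemma}\label{nonvan}
For each admissible $\pi$ there is a newform $f\in S_2(\Gamma_0(N^2))$ with $L(f,1)\ne0$ whose differential $\omega_f$, pulled back to $X$, generates $\pi$.
\end{lemma}
\begin{proof}
The $D$-invariant $\pi$-isotypic forms are orthogonal to the oldforms, because $\pi_p^B=0$. They are stable under the Hecke operators prime to $N$, so they are spanned by newforms, each generating $\pi$. The modular symbol $\e_\pi\e_D\{0,\infty\}$ has zero boundary, again because $\pi_p^B=0$. The character of $\pi$ is real. It therefore suffices to show that this symbol is nonzero.

Suppose it is zero. By Manin \cite{Manin}, the homology of $X$ relative to the cusps is the quotient of $\C[\Gamma]$ by the left ideal generated by $1+w$ and $1+wu+(wu)^2$. Hence a generator $c$ of $\pi^D$ lies in $\pi^w+\pi^{wu}$. Since $wc=-c$, there is $\Theta\in\pi^{wu}$ with
\[
c=(1-w)\Theta=(1-u)\Theta.
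\]

Write $N=\ell M$, $\pi=\pi_\ell\otimes\pi'$ and $c=c_\ell\otimes c'$. The vector $c'$ is a sum of eigenvectors $c'_\xi$ of $u$, one for each primitive $M$th root of unity $\xi$. The corresponding component of $\Theta$ is $(1-\xi u)^{-1}c_\ell\otimes c'_\xi$. Averaging over the diagonal group modulo $M$ sends $c'_\xi$ to $c'/\varphi(M)$, and kills the other eigenspaces of $u$ on $\pi'$. As $wc'=c'$, we obtain
\begin{equation}\label{Psi}
c_\ell=(1-w)\Psi,\qquad\Psi=\frac1{\varphi(M)}\sum_\xi(1-\xi u)^{-1}c_\ell.
\end{equation}

The numbers $\varphi(M)$ and $1-\xi$ are units above $\ell$. So $\Psi$ lies in the $\ell$-adic lattice generated by the translates of $c_\ell$, and \eqref{Psi} holds in an irreducible quotient of this lattice in characteristic $\ell$. That quotient is $\mathrm{Sym}^{2m}\otimes\det^{-m}$ with $2m\le\ell-1$, or its twist by the quadratic character. Realize it on polynomials, with $u(x,y)=(x,y+x)$. The image of $c_\ell$ is nonzero, fixed by $D$, negated by $w$ and killed by $\sum_{a\bmod\ell}u^a$.

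In the twisted case the image would have to be a multiple of $x^{\ell-1}-y^{\ell-1}$, which is not killed by $\sum u^a$. So we may take it to be $x^my^m$, with $m$ odd. Then $\Psi$ is a combination of the $x^{m+i}y^{m-i}$ with $i\ge0$. The coefficient for $i=1$ is
\[
\frac m{\varphi(M)}\sum_\xi\frac\xi{(1-\xi)^2}=-\frac m{12}\prod_{p\mid M}(p+1)\not\equiv0\pmod\ell.
\]
This monomial occurs in neither $c_\ell$ nor $w\Psi$, contradicting \eqref{Psi}.
\end{proof}

\subsection{Integrality}

\begin{lemma}\label{whit}
Let $q\nmid\#\Gamma$ be a prime, $\psi$ a faithful $\overline\F_q$-valued character of $\langle u\rangle$, and $H'$ a conjugate of the image of $H$ in $\Gamma$. Then $\e_\psi\e_{H'}$ is nonzero on the reduction modulo $q$ of some admissible $\pi$.
\end{lemma}
\begin{proof}
Let $\nu$ be a nonsquare modulo $p$, and embed $a+b\sqrt\nu\in C_p$ as $\mat a{b\nu}ba$, so that $\sigma_p\in D$. Every element of $\Gamma$ is uniquely a product of elements of $D$, $\langle u\rangle$ and the image of $C$. Conjugation by $B$ only changes $\psi$, so we may assume that $H'$ is a $C$-conjugate of $H$.

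Identify $\e_D\overline\F_q[\Gamma_p]\e_{\chi_p}$ with the functions $\phi$ on $\F_p$, via $\sum_a\phi(a)\e_Du^a\e_{\chi_p}$. Write $\psi_p^{\pm}$ for the $p$-component of $\psi^{\mp1}$. Up to a nonzero scalar, $\e_D\e_\psi\e_{H'}\e_\chi$ is then
\[
\bigotimes\psi_p^++\omega\bigotimes\psi_p^-\quad\text{(cubic case, with $\omega^3=1$)},\qquad\bigotimes(\psi_p^++\psi_p^-)\quad\text{(quadratic case)}.
\]
Since $wu^a\in Du^{-a}(a+\sqrt\nu)$, we have $(w\phi)(a)=y_p(a)\phi(-a)$, where $y_p(a)=\chi_p(\sqrt\nu-a)$. The $D$-invariants of the Steinberg representation are spanned by its $B$-fixed vector and the $w$-translate of that vector. So the Steinberg component of our space lies in the span of $1$ and $y_p$.

Apply $1+s_pw$ in each factor. It suffices to show that the result is nonzero after dividing each factor by $\langle1,y_p\rangle$. For then it acts nontrivially on some $\pi$ without Steinberg factors, and such a $\pi$ is admissible. The function $\psi_p^\pm$ becomes $\phi_p^\pm=\psi_p^\pm+s_py_p\psi_p^\mp$.

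If $p\ge11$, then $y_p$ takes two values at least three times each. A nonzero combination of $1,\psi_p^+,\psi_p^-$ has at most two zeros. So these three functions and their products with $y_p$ are independent. Hence $\phi_p^+$ and $\phi_p^-$ are independent modulo $\langle1,y_p\rangle$.

If $p=5$, then $y_5$ takes a primitive cube root of unity $\omega'$ at two points $a\ne b$, and
\[
\phi_5^+(a)-\phi_5^+(b)=(\psi_5^+(a)-\psi_5^+(b))(1-\omega'\psi_5^-(a+b))\ne0.
\]
So $\phi_5^+\notin\langle1,y_5\rangle$. As $\ell\ge11$, the tensor is nonzero in every case.
\end{proof}

\begin{proposition}\label{integral}
Condition \eqref{inv} implies $j\in\Z$.
\end{proposition}
\begin{proof}
We follow Mazur's method \cite{Mazur}. Suppose $\ord_qj<0$. By Lemma \ref{ns}, $q>p+1$ for all $p\mid N$, so $q\nmid\#\Gamma$. Since $p\nmid\#G(p)$, we have $N\mid\ord_qj$. Let $t_0$ be an $N$th root of the Tate parameter, so that $\ord_qt_0\ge1$. It defines a point $P\in X(\overline\Q_q)$ in the residue disc of a cusp above $\infty\in X_0(N^2)$, with local parameter $t$. For some conjugate $H'$ of $H$, the divisor $\sum_{h\in H'}hP$ is defined over $\Q$.

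Let $b_1(\omega)$ be the coefficient of $dt$ in a differential $\omega$ at this cusp. This functional transforms under $u$ by a faithful character $\psi$. Choose $\pi$ by Lemma \ref{whit} and $f$ by Lemma \ref{nonvan}. The translates of $\omega_f$ have $q$-integral expansions and span a lattice with irreducible reduction. On that reduction $b_1\ne0$, since $b_1(\omega_f)=1$, so $b_1$ has the same kernel as $\e_\psi$. Hence for some $g\in\Gamma$ the differential
\[
\sum_{h\in H'}h^*g^*\omega_f=\sum_{n\ge1}b_nt^{n-1}\,dt
\]
has integral coefficients with $b_1$ a unit.

The quotient $A_f$ of $J_0(N^2)$ has finitely many rational points \cite{KoLo}, and cusps map to torsion points. Taking the $q$-adic logarithm of the image of $\sum ghP$ gives $\sum b_nt_0^n/n=0$. This is impossible, because the first term has smaller valuation than all the others.
\end{proof}

\subsection{An Upper Bound for $j$}
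Let $\mathcal X$ be the set of nontrivial characters arising from one cubic relation, or from two independent quadratic relations. Thus $\#\mathcal X$ is 2 or 3. Let $N_\chi$ be the conductor of $\chi\in\mathcal X$, with $k_\chi$ prime factors, and now let $N$ be the least common multiple of the $N_\chi$. Assume $|j|>10^{10}$, and write $j=j(\tau)$ with $z=e^{2\pi i\tau}$ real and small. Then $L=-\log|z|$ is within $10^{-7}$ of $\log|j|$.

\begin{proposition}\label{runge}
Put $\eta=2\prod_{p\mid N}(1+\frac12p^{-3/2})-2$ and $H_Y=\sum_{r\le Y}1/r$. For every integer $Y\ge1$,
\[
\frac{\#\mathcal X}{12}L\prod_{p\mid N}(1-p^{-2})\le H_Y+10^{-9}+\sum_{\chi\in\mathcal X}2^{k_\chi}\left(\frac{H_Y}{N_\chi}+\frac{2\sqrt{N_\chi}}L\Big(\frac1{Y+\frac12}+\frac\eta Y\Big)\right).
\]
\end{proposition}
\begin{proof}
Fix $\chi$, and put $M=N_\chi$ and $e(x)=e^{2\pi ix}$. Let $F_\chi(m,a)$ be the real part of $\chi$ at the point $(m\tau+a)/M$, taken to be 0 unless the point has order $M$. We may assume $F_\chi(0,1)=1$. In the quadratic case this is a choice of sign. In the cubic case it holds because complex conjugation fixes $\pm1/M$ and exchanges $\chi$ and $\bar\chi$. Thus
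\[
F_\chi(m,a)=\operatorname{Re}\prod_{p\mid M}\chi_p(m\theta_p+a),\qquad\theta_p\in\F_{p^2}\setminus\F_p.
\]
It follows that
\begin{equation}\label{pos}
\sum_{\chi\in\mathcal X}F_\chi\ge-1.
\end{equation}
In the quadratic case this uses that each $p\mid N$ divides exactly two of the conductors.

Put $S(m,r)=\sum_{a\bmod M}F_\chi(m,a)e(ar/M)$. Working one prime at a time, we get three facts. First, $S(m,r)=S(r,m)$, by homogeneity. Second, $S(m,0)$ is the Ramanujan sum modulo $M$. Third, by Weil's bound, $|S(m,r)|\le d\prod_{p\mid M/d}2\sqrt p$, where $d=\gcd(m,r,M)$.

Since $M$ has at least two prime factors, the $12M$th powers of the Siegel functions $g_P$, for $P$ of order $M$, are units over $\Z[j]$ \cite[Chapter 2]{KL}. By \eqref{inv} and Proposition \ref{integral}, their product with exponents $\chi+\bar\chi$ takes the value $\pm1$ at $\tau$. We take logarithms in the product expansion of $g_P$. The leading powers of $z$ contribute
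\[
-\frac L2\sum_{m=0}^{M-1}S(m,0)B_2(m/M)=-\frac{LM}{12}\prod_{p\mid M}(1-p^{-2}),
\]
where $B_2$ is the Bernoulli polynomial. The factors $1-e(a/M)$ contribute 0. Expanding the other factors gives
\begin{equation}\label{unit}
\frac L{12}\prod_{p\mid M}(1-p^{-2})=\sum_{r\ge1}\frac{R_\chi(r)}r,\qquad R_\chi(r)=-\frac2M\operatorname{Re}\sum_{m\ge1}S(m,r)e(mr\tau/M).
\end{equation}

For $r\le Y$ we use the symmetry of $S$ and the Fourier series of the Poisson kernel:
\[
R_\chi(r)=\frac{S(r,0)}M-\sum_{a\in\Z}F_\chi(r,a)\frac{r\operatorname{Im}\tau}{\pi|r\tau+a|^2}.
\]
The weights are positive, do not depend on $\chi$, and have sum $(1+z^r)/(1-z^r)$. Moreover $|S(r,0)|\le\gcd(r,M)$. By \eqref{pos},
\[
\sum_\chi\sum_{r\le Y}\frac{R_\chi(r)}r\le H_Y+10^{-9}+\sum_\chi\frac{2^{k_\chi}H_Y}{N_\chi}.
\]

For $r>Y$ we use Weil's bound and $\sum_{d\mid m}|e(mr\tau/M)|\le M/(drL)$. These give
\[
|R_\chi(r)|\le\frac{2^{k_\chi+1}\sqrt M}{rL}\sum_{d\mid\gcd(r,M)}\ \prod_{p\mid d}\frac1{2\sqrt p}.
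\]
The sum of $r^{-2}$ over the multiples $r>Y$ of $d$ is at most $2/(dY)$, and for $d=1$ it is at most $1/(Y+\frac12)$. Summing \eqref{unit} over $\chi$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{rel}}
Any relation forces $j\in\Z$, so by Theorems \ref{images}(i) and \ref{known}(iv) it involves neither 11 nor 17. Suppose there is a cubic relation, or two independent quadratic ones. Let $N$ have $k$ prime factors, and put
\[
\Lambda=\log N,\qquad x=2^k\sqrt N/\Lambda.
\]
In each case below, the lower bound we give for $|j|$ exceeds $10^{10}$.

\emph{A cubic relation with $5\mid N$.} Write $t=a/b$ in lowest terms in \eqref{j5}. Integrality gives $|a^2+ab-b^2|\in\{1,5\}$. For $p\mid N/5$, the valuation $\ord_pj$ is at least 4 and prime to 3, so $p^4\mid a+b$. Since $2a^2-3ab+3b^2\ge\frac{15}{32}(a+b)^2$, we get $|j|\ge(N/5)^{28}/243$. As $N\ge115$, this gives $L\ge17\Lambda$. But Proposition \ref{runge} with $Y=N$ gives $0.95L\le8\Lambda+1$.

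\emph{A cubic relation with $5\nmid N$.} Here $|j|\ge N^4$, and the primes dividing $N$ are at least 23 and congruent to 5 modulo 6. Take $Y=\lfloor x\rfloor\ge15$. From $H_Y\le\log(Y+\frac12)+0.578$ we get
\[
H_Y+\frac x{Y+\frac12}\le\log x+1.579,\qquad\frac{12\cdot2^kH_Y}N<0.24.
\]
Proposition \ref{runge} now gives
\begin{equation}\label{num}
\Big(1-4\sum_{p\mid N}p^{-2}\Big)\Lambda+6\log\Lambda\le4.16k+9.72+6.4\eta.
\end{equation}

If $k=2$, then $\sum p^{-2}<0.0031$ and $\eta<0.016$, so the right side is below $18.15$. The left side exceeds $18.3$ for $N\ge23\cdot41$. This leaves $N=23\cdot29$, where the left side exceeds $17.6$. In that case $j$ is even. Otherwise a Frobenius at 2 would have trace $\pm1$ and discriminant $-7\equiv4^2\pmod{23}$, which is impossible in $\Nn(23)$. So $|j|\ge2N^4$, which adds $0.69$ to the left side and gives a contradiction.

If $k\ge3$, comparison with an integral gives $\sum p^{-2}\le1/120$ and $\eta\le0.076$. Also $6\log\Lambda>13.94$. So \eqref{num} implies
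\[
\sum_{p\mid N}(0.966\log p-4.16)\le-3.73.
\]
Only $p=23,29,41,47,53,59,71$ can give negative terms, and these have sum greater than $-3.65$. This proves (i).

\emph{Two quadratic relations.} Here $|j|\ge N^3-1728$ and $k\ge3$, and the primes are at least 19 and congruent to 3 modulo 4. Thus $\sum p^{-2}\le1/68$ and $\eta<0.13$. The three conductors are distinct and at least $19\cdot23$, so
\[
\sum_\chi2^{k_\chi}/N_\chi\le12/437,\qquad\sum_\chi2^{k_\chi}\sqrt{N_\chi}\le1.23\cdot2^k\sqrt N.
\]
Proposition \ref{runge} with $Y=\lfloor x\rfloor\ge97$ gives $2.955\Lambda\le4.11(\log x+0.584)+3.75$. Hence
\[
\sum_{p\mid N}(0.9\log p-2.85)+4.11\log\Lambda\le6.2.
\]
The sum exceeds $-0.3$ and the second term exceeds $9.2$. This contradiction proves (ii).\qed

\section{Curves with No Intransitive Prime}\label{s:none}

\begin{proposition}\label{none}
If $\Sigma$ contains no prime, then $\delta(v)\ge1/12$ for all $v$.
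\end{proposition}
\begin{proof}
For $p\ge5$, the group $\bG_p$ has order dividing 6, and $-1\in A_p$. Suppose $G(3)=\Nn(3)$, and take $g$ in a Sylow pro-2 subgroup of $G$ with order 8 modulo 3. Then $g^2$ acts as $\pm1$ on $W_2$ and trivially on $W_p$ for $p\ge5$. By Lemma \ref{star}, $A_3$ contains $\pm g^2$. So in Lemma \ref{small}(v) we may replace $C_3$ by $C_3/C_3^2$. Whether or not $G(3)$ is full, we now have $-1\in A_3$, and hence $-1\in A_2$.

Lemma \ref{count} therefore applies to the following list:
\begin{itemize}
\item the class $c_2$ of the points of order 2, which has sign $\kappa_\Delta$;
\item $\alpha_2=\kappa_{-\Delta}$ if $G(4)\le\Nn(4)$, coming from the norm on $V_2$ modulo 4;
\item $\alpha_3$ if $G(3)=\Nn(3)$, and $c_3,z_3$ if 3 is wild;
\item $c_5'$ if $G(5)=S_4(5)$;
\item $\alpha_p$ for type (b), $c_p$ for type (c), and $\alpha_7,z_7$ for type (d).
\end{itemize}
By Theorem \ref{rel}(i) and comparison of signs, the cubic classes other than $c_2$ and $c_3$ are independent. If there is no prime of type (c), then all those other than $c_2$ are independent.

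Let $s\le1$ be the number of relations among the $\alpha_p$ with $p\ge11$. Then $r_2$ is at most $s$ plus the number of $\alpha_2,\alpha_3,\alpha_7$ on the list. If $s=1$, then $j\in\Z$ and $G$ has index above 504. In that case Theorem \ref{known}(iv) shows that $\alpha_7$ is absent and $G(9)\not\le\Nn(9)$. The character $\alpha_7$ is also absent if 3 is wild, since $\Nn(7)\cap\SL_2$ has no element of order 3.

\emph{Case 1: $G(3)$ is full and $3$ is not wild.} Then $r_2\le2$ and $r_3\le1$.

\emph{Case 2: $G(3)=\Nn(3)$.} Then $r_2\le3$. Since $j$ is a cube, there are no primes of type (c) or (d), so $r_3\le1$. Suppose $r_3=1$. If 3 is wild, then $s=0$ and $\alpha_7$ is absent. Otherwise $c_2=\pm c_5'$, so $\Delta\sim5$; then $\alpha_2$ is absent and there is no prime of type (b). Either way $r_2\le2$.

\emph{Case 3: $G(3)$ is full and $3$ is wild.} Then $r_3\le2$. Let $p$ have type (b). The subgroup of order 3 in $\Phi$ lies in $C_p\cap\SL_2$, so $p\equiv2\pmod3$. On the decomposition group at 3, the character $\kappa_{-p}$ is therefore trivial. There $\epsilon_p$ and $\kappa_\Delta$ both give the conjugation action on this subgroup, so $\alpha_p=\kappa_\Delta$. But $\alpha_2$ restricts to neither 1 nor $\kappa_\Delta$, as $\ord_3\Delta$ is odd. So $\alpha_2$ occurs in no relation, and $r_2=s$.

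If $s=1$, then $j$ is one of the integral values of \eqref{j9}. At these, the numerator of the factor $2t^3+3t^2-3t-5$ is at most 101 in absolute value. So no prime has type (c), and $r_3\le1$.

In all cases $2^{r_2}3^{r_3}\le12$.
\end{proof}

\section{Curves with an Odd Intransitive Prime}\label{s:odd}

\begin{lemma}\label{thirteen}
Suppose $E$ has a $13$-isogeny. Then $G(5)\not\le\Ns(5)$ and $G(7)\not\le\Ns(7)$. If $G(5)=S_4(5)$, then the $G$-set of three pairs of lines is not isomorphic to the set of points of order $2$.
\end{lemma}
\begin{proof}
Suppose otherwise, and put $(m,q)=(5,11)$, $(7,5)$ or $(10,7)$ in the three cases. We get a $G$-stable subset $O\subset\PP^1(\Z/m\Z)$ of size 2, 2 or 6.

First suppose $\ord_qj<0$. Replacing $E$ by the isogenous curve if necessary, we may assume that the kernel of the isogeny is $\mu_{13}$ on the Tate curve. Let $t$ be an $m$th root of the Tate parameter. The odd part of $m$ divides $\ord_qj$, so $\ord_qt\ge1/2$. In each of the levels $13m=65,91,130$ there is a newform $f=\sum a_nz^n$ with $L(f,1)\ne0$. Put $F(z)=\sum a_nz^n/n$.

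The points $(E/Z,(E[m]+\mu_{13})/Z)$, for $Z\in O$, form a rational divisor on $X_0(13m)$. So their $q$-adic logarithms along $\omega_f$ have sum zero. If $Z=\langle\zeta t\rangle$, the logarithm is $F(\zeta t)$. If $Z\cap\mu_m$ has order $d>1$, an Atkin--Lehner involution shows that it is $\pm F(\zeta t^d)$ for some root of unity $\zeta$. Hence the sum of the $\zeta$ with $\langle\zeta t\rangle\in O$ is not a unit at $q$.

For prime $m$ this is a sum of one or two $m$th roots of unity. For $m=10$ we may take the pairs to be $\{\infty,0\}$, $\{\pm1\}$, $\{\pm2\}$. Up to a root of unity, the sum is then a difference of two of $1$ and $(-1\pm\sqrt5)/2$. All these numbers are units at $q$, a contradiction.

So the reduction at $q$ is potentially good. A Frobenius element has integral trace $a$ with $a^2\le4q$, and $a^2-4q$ is a square modulo 13.
\begin{itemize}
\item For $q=11$ this gives $|a|\in\{1,2,3\}$. An element of $\Ns(5)$ with nonzero trace is diagonal, so its discriminant is a nonzero square modulo 5 or is divisible by 25. This fails for $-43$, $-40$ and $-35$.
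\item For $q=5$ it gives $|a|\in\{2,4\}$, and $-16$ and $-4$ are nonsquares modulo 7.
\item For $q=7$ it gives $|a|\in\{1,4,5\}$. The first two have projective order 6 modulo 5. The last has projective order 2 modulo 5, but order 3 modulo 2.\qedhere
\end{itemize}
\end{proof}

\begin{proposition}\label{odd}
If $2\notin\Sigma$ and $\Sigma$ contains an odd prime $r$, then every $v$ is harmless.
\end{proposition}
\begin{proof}
We have $r\in\{3,5,7,13\}$, and $r$ is unique by Lemmas \ref{sigma}(i) and \ref{thirteen}. By Lemma \ref{sigma}(ii) and Theorem \ref{known}(iii), $G(4)\not\le\Nn(4)$. So $W_2$ is a quotient of the three points of order 2.

We claim that a prime $p\ge5$ with $G(p)=\Nn(p)$ is negligible, unless $r=13$ and $p$ has type (d). If $E[r]$ is irreducible, there is no such prime, by Theorem \ref{known}(ii). Suppose $E$ has an $r$-isogeny with $r\ge5$. In types (b) and (c), Frobenius at $p$ inverts an inertia element of order 3, 4 or 6 in $\SL_2(\F_r)$, which is impossible in a Borel subgroup. Type (d) needs $r\ne7$ and $3\mid\#G(r)$.

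Finally, suppose $E$ has a 3-isogeny. Then $j\in\Z$ by Theorem \ref{known}(i) and Lemma \ref{ns}, so
\[
j=(h+27)(h+3)^3/h=1728+(h^2+18h-27)^2/h\qquad\text{with }h\mid3^6.
\]
Types (b) and (c) cannot occur. Type (d) gives $h=1$ or $3^6$. Then a twist of $E$ has good reduction outside $2,3,7$, and $j$ is settled. This proves the claim.

\emph{Case 1: $r=5$.} The order of $G(5)$ is prime to 3, so 3 is not wild. All $\bG_p$ with $p$ odd then have order prime to 3, so 2 is negligible. If $G(3)$ is full, then $v$ descends to a power of 5. If $G(3)=\Nn(3)$, then $v$ descends to level 15, by Theorem \ref{images}(iii) and Lemmas \ref{sigma}(iv) and \ref{ns}.

\emph{Case 2: $E$ has an isogeny of degree $r=7$ or $13$.} By Theorem \ref{known}(iii), $G(3)$ is full. A Borel subgroup modulo $r$ has no nonabelian subgroup of order 12, so 3 is negligible. The groups $\bG_7$ and $\bG_{13}$ are abelian. If 5 is not negligible, then $\bG_5=S_3$, and $\ker(G\to\bG_2)$ has central, hence trivial, image in it. So $W_5\cong W_2$. For $r=13$ this contradicts Lemma \ref{thirteen}. For $r=7$ it gives $10\in\Sigma$, hence $70\in\Sigma$. Thus 5 is negligible, and for $r=7$ the vector $v$ descends to level 14.

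Let $r=13$. The condition $\Delta\sim1$ defines an elliptic curve over $X_0(13)$ of conductor 52 and rank 0. So $G(2)=S_3$ by Theorem \ref{MR}. Since $\bG_2$ is abelian by Lemma \ref{star}, the prime 2 is negligible. We show that 7 is negligible too, so that $v$ descends to a power of 13.

If it is not, then $z_7$ or $\alpha_7$ factors through the pair $(\lambda,\lambda')$ of diagonal characters modulo 13. The reduction at 2 and 3 is potentially good by Lemma \ref{ns}. Frobenius elements $\phi_2,\phi_3$ are reducible modulo 13 and lie in $\Nn(7)$, which forces their traces to be $\pm2$ and $0$. So $\lambda^4$ and $\lambda'^4$ take the value 9 at both, whereas $z_7(\phi_2)\ne z_7(\phi_3)$. Next, $\lambda^6$ and $\lambda'^6$ are $-1$ at $\phi_3$ and have product $\kappa_{13}$. Hence they are independent, and $\alpha_7$ would be one of these three characters. But $\alpha_7(\phi_3)=\alpha_7(\phi_2)=1$, while $\kappa_{13}(\phi_2)=-1$.

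\emph{Case 3: $G(7)=\Ns(7)$.} The module $\g_1(G_7)$ contains the scalars. It also contains the antidiagonal matrices, since otherwise $G(49)\le\Ns(49)$ and $49\in\Sigma$. So $W_7$ is a quotient of $V_7$ modulo 7. Argue as in the first paragraph of the proof of Proposition \ref{none}, with 7 in place of 2. We find that $-1\in A_7$, and that the other primes contribute at most $\alpha_3$ and $c_2,c_3,z_3,c_5'$.

The group $G^0$ acts on $E[7]/\pm1$ by two diagonal cubic characters $a,a'$. Their sum is $\pm z_7$, and their difference has nontrivial sign. So $c_3,z_3,c_5'$ together with either one of $a,a'$ are independent. Divide each three-element set by its translations, and divide the orbit of $v_7$ modulo 7 by $\pm(\mu_3\times\mu_3)$. The product of the quotients is a single $G$-orbit, because $3,21\notin\Sigma$. Now count as in Lemma \ref{count}. If $v_7$ lies on an axis, only one of $a,a'$ matters, and $\delta(v)\ge\frac14\cdot\frac13$. Otherwise $\delta(v)\ge\frac34\cdot\frac19$.

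\emph{Case 4: $r=3$.} By Lemma \ref{sigma}(iii), all $p\ge5$ are negligible. If $G(3)=\Ns(3)$, then $\delta(v)\ge\frac12\cdot\frac13$ by Lemma \ref{small}(iii). So let $E$ have a 3-isogeny.

Suppose the isogeny class has a cyclic 9-isogeny. The middle curve has $j$-invariant $t^3(t^3+216)^3/(t^3-27)^3$, and $\Delta\sim t^3-27$. The rational points on $y^2=x^3-27$ and $y^2=x^3+1$ show that $\Delta\not\sim1,-3$. The chief factors of $G_3$ of order 3 have character 1 or $\kappa_{-3}$. So 2 is negligible by Lemma \ref{star}, and $v$ descends to a power of 3.

Otherwise, choose a basis such that $G_3$ is upper triangular modulo 3 and contains $\iota=\mat100{-1}$. Let $\mathfrak r$ be the radical of the order $\mat{\Z_3}{\Z_3}{3\Z_3}{\Z_3}$. Put $P_i=1+\mathfrak r^i$ and $P=G_3\cap P_1$. We note three properties of $P$.
\begin{itemize}
\item It contains $P_3$, by Theorem \ref{images}(ii) for $E$ and the isogenous curve.
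\item It contains an element $g$ whose upper right and lower left entries have valuations 0 and 1, since there are no further isogenies.
\item It contains some $d=\mat a00{a'}$ with $aa'\not\equiv1\pmod9$, since the centralizer of $\iota$ surjects onto $\det P$.
\end{itemize}

As $\bG_3$ is a quotient of $G(2)$, the group $A_3$ contains the cubes and commutators of $P$. The cubes of $P_3$ give $P_5$, and $[g,P_3]$ and $d^3$ span $P_4/P_5$. Hence $A_3\supseteq P_4$, and $v$ descends to level 54. It descends to level 18 if $A_3$ contains an element of $P_3$ whose lower left entry has valuation 2. If $G(2)$ is cyclic, $[\iota,\mat1091]$ is such an element. If $a\not\equiv a'\pmod9$, then $[g,d]$ is one. In the remaining case $G_3$ contains all scalars, and they lie in $A_3$ because $G(2)=S_3$. So $Gv$ is the preimage of an orbit in $\PP^1(\Z/54\Z)$. Since $27,54\notin\Sigma$, again $v$ descends to level 18.

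Finally, $X_1(18)$ has genus 2, while $\deg x_{18}(v)\ge\deg x_2(v)=3$. The proper divisors of 18 give genus 0. So $v$ is harmless.
\end{proof}

\section{Curves with a Point of Order Two}\label{s:two}

Suppose $2\in\Sigma$, and write $E\colon y^2=x(x^2+ax+b)$. Put $h=16(a^2-4b)/b$, so that
\[
j=(h+16)^3/h,\qquad b\sim h+64,\qquad\Delta\sim bh.
\]
Passing to the 2-isogenous curve exchanges $b$ and $\Delta$ modulo squares. The double cover $\sqrt h$ of $X_0(2)$ is branched at the two cusps. Each of $\sqrt b$ and $\sqrt\Delta$ is branched at one cusp and at the elliptic point.

The group of matrices modulo 4 that are upper triangular modulo 2 has Frattini quotient given by $\kappa_b,\kappa_h,\kappa_{-1}$. Therefore:
\begin{equation}\label{full}
\text{if $b,h,-1$ are independent modulo squares, then }\g_1(G_2)=M_2(\F_2).
\end{equation}
In that case the commutators of $G_2\cap(1+2M_2(\Z_2))$ give $\sll$ in the second layer. So they generate $\SL_2(\Z_2)\cap(1+4M_2(\Z_2))$ topologically.

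\begin{proposition}\label{two}
If $2\in\Sigma$ and $G(3)\ne\Nn(3)$, then every $v$ is harmless.
\end{proposition}
\begin{proof}
By Theorem \ref{known}(ii) and Lemma \ref{sigma}, every $p\ge5$ is negligible, except for $p=5$ when $E$ has a 5-isogeny. Since $G_2$ is a pro-2 group, 3 is not wild. If $G(3)$ is full and there is no 5-isogeny, then $v$ descends to a power of 2. Three cases remain.

\emph{Case 1: $E$ has a $5$-isogeny.} By Lemma \ref{sigma}, $G(3)$ is full. The conditions $b,h,\Delta\sim\pm1$ define six genus one covers of $X_0(10)$. They have conductors 20, 40 and 80 and rank 0. By Theorem \ref{MR}, \eqref{full} applies. Since $\bG_2\cong\bG_5$ is abelian, $v$ descends to level 20. The degree of $x_{20}(v)$ is even, as there is no cyclic 4-isogeny. So it is at least 4, by Theorem \ref{known}(vi). The genus of $X_1(20)$ is 3, and proper divisors of 20 give genus 0.

\emph{Case 2: $E$ has a $3$-isogeny.} Now $\bG_2\cong\bG_3$ has exponent at most 2. The cover $\sqrt{\pm h}$ of $X_0(6)$ has genus 1. So $h\not\sim\pm1$ for every 2-isogeny in the class, by Lemma \ref{sigma}(v). We claim that some curve $E'$, equal or 2-isogenous to $E$, has $\g_1\supseteq\sll$.

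There is no cyclic 8-isogeny, so the graph of 2-isogenies is an edge or a star with three edges. At the center of a star, $-1$ and the six values $\pm h$ give all nontrivial characters of $M_2(\F_2)/\F_2$. Hence $\g_1=M_2(\F_2)$ there. For an edge, choose the end with $b\not\sim-1$. Then either \eqref{full} applies or $\Delta\sim-1$. In the latter case $\g_1$ contains an element of $\sll$ with nonzero lower left entry. That element, its conjugate under $G(2)$ and the identity span $\sll$. This proves the claim.

Taking squares, we get $\g_2(A_2)\supseteq\sll$ on the Tate module of $E'$. So $W_2$ is a quotient of $V_2$ modulo 8. If $E$ has no cyclic 9-isogeny, then $v$ descends to level 72. If it has one, the conditions $b,\Delta\sim\pm1$ define twists of $X_0(36)$ by $\pm1$, which have rank 0. Then \eqref{full} applies to $E$ itself, and $v$ descends to level 108.

If $v$ is not harmless, Lemma \ref{crit} and Theorem \ref{known}(vi) now give $j\in\Z[1/6]$. Moreover $d_p=1$ for all $p\ge5$, because $G_2$ has no element of order 3 and $G(3)$ has none of order 4. So a twist of $E$ has good reduction outside 2 and 3, and $j$ is settled, a contradiction.

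\emph{Case 3: $G(3)=\Ns(3)$.} The curve $X_0(2)\times_{X(1)}X_{\mathrm s}^+(3)$ has genus 0, four cusps and two elliptic points. Each of $\sqrt b,\sqrt h,\sqrt\Delta$ is branched at four of its points. By Lemma \ref{sigma}(v), the numbers $b,h,-1,-3$ are independent modulo squares. So \eqref{full} applies, and $\kappa_{-3}$ does not factor through $G(4)$.

The group $\bG_2\cong\bG_3$ is a quotient of the dihedral group $G(3)$ of order 8. Put $K_n=G_2\cap(1+2^nM_2(\Z_2))$. Suppose $K_1$ has nonabelian image, so that it maps onto $G(3)$. The elements of $K_2$ of determinant one lie in the commutator subgroup, so those of $K_3$ map trivially. These include $[K_1,K_2]$. Thus $K_2$ maps to the center, and $\kappa_{-3}$ factors through $G(4)$, which is false. So $K_1$ has abelian image. With Lemma \ref{small}(iii), this shows that $v$ descends to level 12.
\end{proof}

\begin{proposition}\label{last}
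If $2\in\Sigma$ and $G(3)=\Nn(3)$, then $\delta(v)\ge1/12$ for all $v$.
\end{proposition}
\begin{proof}
By Lemma \ref{sigma}, $4,8,10,16,24,48\notin\Sigma$, both for $E$ and for the 2-isogenous curve. Hence $b,\Delta\not\sim1$. As before, every $p\ge5$ is negligible, and $W_3$ is a quotient of $C_3$. If $v_2$ does not reduce to the rational point of order 2, then its image on the isogenous curve does, and passing to that image halves $\delta$. So we may take $v_2=(1,0)$, with $G_2$ upper triangular modulo 2.

Let $B_1\le B\le K$ be the stabilizers in $G$ of $v_2$, of its line, and of its line modulo 4. Thus $K=\ker\kappa_b$. Up to sign, an element of $K$ acts on $T_2$ as
\[
\begin{pmatrix}1+4\lambda&\beta\\4\gamma&1+2\iota\end{pmatrix}.
\]
The entries $\beta,\gamma,\iota$ are homomorphisms modulo 2. On the lines spanned by $(1,4y)$, the action is $y\mapsto\gamma+(1+2\iota)y$ modulo 4.

\emph{Step 1: $K$ is transitive on these lines, and $B$ and $K$ have the same orbits on $\PP^1(\F_3)$.} Since $8,16,24,48\notin\Sigma$, the stabilizer in $K$ of any line of $E[3]$ is transitive on $y$ modulo 4. It therefore contains an element $g_0$ inducing $y\mapsto y+2$. This element multiplies differences of values of $y$ by factors congruent to 1 modulo 4. By induction, $g_0^{2^n}$ moves every $y$ by $2^{n+1}$ times a unit. So the stabilizer is transitive on $y\in\Z_2$, which gives both claims.

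\emph{Step 2: $Gv_2=v_2+2T_2$.} On the subgroup of $K$ where $\gamma$ is even, $(\lambda,\gamma/2)$ is a homomorphism to $\F_2^2$. It suffices to show that it takes the value $(1,0)$. Indeed, multiplying by an even 2-adic power of $g_0$ then gives an element of $B$ acting on $v_2$ by $\pm5$ modulo 8.

If $\gamma(g)$ is odd, then $g^2$ maps to $(\beta,1+\iota)$. These $g$ generate $K$. So their squares attain $(1,0)$, as a product, unless $\beta$ or $\beta+\gamma+\iota$ vanishes on $K$. The latter character gives the action on the two lifts modulo 8 of the line $(1,2)$ modulo 4, so it is nonzero. The former vanishes only if $h\sim1$. Thus for $h\not\sim1$ we are done, and $B$ is generated by $B_1$, $-1$ and $B\cap G^0$.

Let $h=z^2$. Then $\gamma+\iota\ne0$, so some square maps to $(0,1)$. If $(1,0)$ is not attained, then $\lambda$ vanishes. This means that the $x$-coordinate of the point $P=v_2\bmod8$ lies in the field of definition of $\langle P\rangle$. Scale $x$ so that $x(2P)=1$. The cubic becomes $x(x^2+Ax+1)$, with $A=a/\sqrt b$ and $A^2-4=z^2/16$. The duplication formula gives
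\[
x(P)+1/x(P)=2+2\theta,\qquad\theta^2=A+2,
\]
and $\Q(\theta)$ is the quartic field of $\langle P\rangle$. So $\theta(\theta+2)$ is a square in $\Q(\theta)$.

For a square $\xi$ in a quadratic extension, one of $\operatorname{Tr}\xi\pm2\sqrt{\mathrm N\xi}$ is a square in the base field. So, for a suitable sign of $z$, the number $2A+4+z/2$ is a square in $\Q(A)$. Its norm is $4z$ and its trace is $8+z$. Hence $z=\zeta^2$ with $\zeta^2+4\zeta+8$ a rational square. Since $j$ is a cube, so are $h$ and $\zeta$. We obtain an affine rational point on
\[
y^2=x^6+4x^3+8.
\]

This curve is 5184.a.46656.1 in \cite{LMFDB}, and its Jacobian has rank 0. Its only $\F_7$-points are the reductions of the two points at infinity and of $(0,\pm\sqrt8)$. The differences of these four points are torsion, as the functions $y\pm x^3\pm\sqrt8$ show. Torsion over $\Q_7$ injects under reduction, so every rational point is one of the four, and hence lies at infinity. This contradiction completes Step 2.

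\emph{Step 3.} We now have $\delta(v)\ge\frac13\cdot\frac28$, unless $B_1$ fixes $v_3$ modulo 3. Suppose it does. We first show that $b>0$. This is clear if $h\sim1$. Otherwise $\alpha_3$, being trivial on $B_1$, is trivial on $B$ by Step 2, and on $K$ by Step 1. So $\kappa_b=\alpha_3$, which is even.

Thus complex conjugation $c$ lies in $K$. For a suitable sign, $(v_2\pm cv_2)/2$ lies in $v_2+2T_2$ and is fixed by $\pm c$. By Step 2, $B_1$ contains a conjugate of $\pm c$. So the image of $B_1$ in $\Nn(3)$ is generated by the reflection fixing $v_3$. Since $B$ normalizes $B_1$, it fixes the line of $v_3$, and by Step 1 so does $K$. But $K$ has index 2, and $G$ is transitive on the four lines. This is a contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{s:end}

\begin{proof}[Proof of Theorem \ref{main}]
For settled $j$ this is Lemma \ref{settled}. For any other $j$, Propositions \ref{none}, \ref{odd}, \ref{two} and \ref{last} cover all possibilities. Together with Lemma \ref{crit}(i), they show that every $v$ is harmless.
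\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The 17 values are isolated by the results quoted in the introduction, and there are no others by Theorem \ref{main}. For $j\in\mathcal J$, the algorithm of \cite{BHK} returns the eight points in question \cite[Table 1]{BHK}. By \cite[\S8]{BHK}, an isolated point above $j$ maps to one of them, and a sporadic point maps to a sporadic one. Those of degrees 3 and 6 are sporadic, and those of degrees 9 and 18 are not \cite[\S\S1, 8]{BHK}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BBHJM} J. Balakrishnan, L. A. Betts, D. Hast, A. Jha, J. S. M\"uller, \emph{Rational points on the non-split Cartan modular curve of level 27 and quadratic Chabauty over number fields}, preprint (2025).
\bibitem{BDMTV} J. Balakrishnan, N. Dogra, J. S. M\"uller, J. Tuitman, J. Vonk, \emph{Explicit Chabauty--Kim for the split Cartan modular curve of level 13}, Ann. of Math. 189 (2019); \emph{Quadratic Chabauty for modular curves: algorithms and examples}, Compos. Math. 159 (2023).
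\bibitem{BP} Y. Bilu, P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. 173 (2011).
\bibitem{BPR} Y. Bilu, P. Parent, M. Rebolledo, \emph{Rational points on $X_0^+(p^r)$}, Ann. Inst. Fourier 63 (2013).
\bibitem{Bourdon} A. Bourdon, \emph{On the finiteness of isolated $j$-invariants for $X_1(N)$}, arXiv:2608.19354.
\bibitem{BE} A. Bourdon, \"O. Ejder, \emph{Rational isolated $j$-invariants from $X_1(\ell^n)$ and $X_0(\ell^n)$}, arXiv:2506.19560.
\bibitem{BELOV} A. Bourdon, \"O. Ejder, Y. Liu, F. Odumodu, B. Viray, \emph{On the level of modular curves that give rise to isolated $j$-invariants}, Adv. Math. 357 (2019).
\bibitem{BGRW} A. Bourdon, D. Gill, J. Rouse, L. Watson, \emph{Odd degree isolated points on $X_1(N)$ with rational $j$-invariant}, arXiv:2006.14966.
\bibitem{BHK} A. Bourdon, S. Hashimoto, T. Keller, Z. Klagsbrun, D. Lowry-Duda, T. Morrison, F. Najman, H. Shukla, \emph{Towards a classification of isolated $j$-invariants}, Math. Comp. 94 (2025), 447--473.
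\bibitem{Casselman} W. Casselman, \emph{The restriction of a representation of $\GL_2(k)$ to $\GL_2(\mathfrak o)$}, Math. Ann. 206 (1973).
\bibitem{Chiloyan} G. Chiloyan, \emph{2-adic Galois images of non-CM isogeny-torsion graphs}, arXiv:2302.06094.
\bibitem{DGJ} H. Daniels, E. Gonz\'alez-Jim\'enez, \emph{Serre's constant of elliptic curves over the rationals}, arXiv:1812.04133.
\bibitem{DR} H. Daniels, J. Rouse, \emph{Near coincidences and nilpotent division fields}, arXiv:2409.00881.
\bibitem{DM} H. Darmon, L. Merel, \emph{Winding quotients and some variants of Fermat's last theorem}, J. Reine Angew. Math. 490 (1997).
\bibitem{DEHMZ} M. Derickx, A. Etropolski, M. van Hoeij, J. Morrow, D. Zureick-Brown, \emph{Sporadic cubic torsion}, Algebra Number Theory 15 (2021).
\bibitem{DD} T. Dokchitser, V. Dokchitser, \emph{Surjectivity of mod $2^n$ representations of elliptic curves}, Math. Z. 272 (2012).
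\bibitem{Elkies} N. Elkies, \emph{Elliptic curves with 3-adic Galois representation surjective mod 3 but not mod 9}, arXiv:math/0612734.
\bibitem{Furio} L. Furio, \emph{Effective bounds for adelic Galois representations attached to elliptic curves over the rationals}, arXiv:2412.10340.
\bibitem{FL} L. Furio, D. Lombardo, \emph{Serre's uniformity question and proper subgroups of $C_{ns}^+(p)$}, arXiv:2305.17780.
\bibitem{Greenberg} R. Greenberg, \emph{The image of Galois representations attached to elliptic curves with an isogeny}, Amer. J. Math. 134 (2012); R. Greenberg, K. Rubin, A. Silverberg, M. Stoll, \emph{On elliptic curves with an isogeny of degree 7}, Amer. J. Math. 136 (2014).
\bibitem{vH} M. van Hoeij, \emph{Low degree places on the modular curve $X_1(N)$}, arXiv:1202.4355.
\bibitem{KM} M. Kenku, F. Momose, \emph{Torsion points on elliptic curves defined over quadratic fields}, Nagoya Math. J. 109 (1988).
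\bibitem{KoLo} V. Kolyvagin, D. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).
\bibitem{KL} D. Kubert, S. Lang, \emph{Modular Units}, Springer, 1981.
\bibitem{LL} S. Le Fourn, P. Lemos, \emph{Residual Galois representations of elliptic curves with image contained in the normaliser of a non-split Cartan}, Algebra Number Theory 15 (2021).
\bibitem{Lemos} P. Lemos, \emph{Some cases of Serre's uniformity problem}, arXiv:1808.03110.
\bibitem{LMFDB} The LMFDB Collaboration, \emph{The $L$-functions and modular forms database}.
\bibitem{Manin} Y. Manin, \emph{Parabolic points and zeta functions of modular curves}, Izv. Akad. Nauk SSSR 36 (1972).
\bibitem{MR} J. Mayle, J. Rouse, \emph{Rational points on modular curves via maps to elliptic curves with rank zero}, arXiv:2601.17202.
\bibitem{Mazur} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978).
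\bibitem{Najman} F. Najman, \emph{Torsion of rational elliptic curves over cubic fields and sporadic points on $X_1(n)$}, Math. Res. Lett. 23 (2016).
\bibitem{RSZB} J. Rouse, A. Sutherland, D. Zureick-Brown, \emph{$\ell$-adic images of Galois for elliptic curves over $\Q$}, Forum Math. Sigma 10 (2022).
\bibitem{Serre} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).
\bibitem{SZ} A. Sutherland, D. Zywina, \emph{Modular curves of prime-power level with infinitely many rational points}, Algebra Number Theory 11 (2017).
\bibitem{Terao} K. Terao, \emph{Degrees of points with rational $j$-invariant on $X_0(n)$ and $X_1(n)$}, arXiv:2507.13199.
\bibitem{Tz} N. Tzanakis, \emph{The Diophantine equation $x^3-3xy^2-y^3=1$ and related equations}, J. Number Theory 18 (1984).
\bibitem{Zywina} D. Zywina, \emph{On the possible images of the mod $\ell$ representations associated to elliptic curves over $\Q$}, arXiv:1508.07660.
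\end{thebibliography}
\end{document}
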